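# Rare impurities in matrix products of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study products of matrices in which the order of the factors is chosen by an adversary. We prove that, for typical matrices, cancellation in such a product is bounded by the information needed to describe it, provided the matrices preserve a suitable complex cone. There are three main applications.

1) In every simple Lie group of Hermitian type, in particular in $Sp(2d,\mathbb R)$, the exponential growth of the powers of an element survives a positive proportion of typical foreign factors. Bochi and Fayad conjectured this for $SL(2,\mathbb R)$.

2) In every dimension $d\ge2$ the lower spectral radius is discontinuous at almost every point of a non-empty open set of pairs of $d\times d$ matrices.

3) For almost every tuple of symplectic matrices, the sum of the positive Lyapunov exponents is continuous at every shift-invariant measure of zero entropy.

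The proofs combine a measure-valued quasi-morphism with a multiscale coding argument.

## 1. Introduction and main results

Can a small proportion of foreign factors destroy the exponential growth of the powers of a matrix? The foreign factor is fixed and typical, but it may be inserted at arbitrary places. Earlier work on this question concerns $2\times2$ matrices and proportions tending to zero. Here we treat positive proportions and matrices of arbitrary size.

### 1.1 Resistant pairs

Consider products of two matrices $H$ and $R$. The factors equal to $R$ are called *impurities*.

**Definition 1.1.A.** The pair $(H,R)$ *resists impurities* if there are $\varepsilon,c>0$ and $\lambda>1$ such that every product of length $n$ with at most $\varepsilon n$ impurities has norm at least $c\lambda^n$.

**Example 1.1.B.** Let $H=\mathrm{diag}(2,1/2)$, and let $R=\mathrm{Rot}(\theta)$ be a rotation. If $j\theta\equiv\pi/2 \pmod \pi$, then $H^aR^jH^a=R^j$ for all $a$. Thus resistance fails for a dense set of angles.

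The Bochi–Fayad conjecture ([BF]; see [BM, §7] and [M]) asserts that, nevertheless, almost every pair consisting of a hyperbolic and an elliptic element of $SL(2,\mathbb R)$ resists impurities. Avila and Roblin [AR] proved exponential growth for $o(n/(\log n\log\log n))$ impurities.

### 1.2 Groups of Hermitian type

Throughout, $G$ is a connected non-compact simple Lie group with finite centre whose symmetric space is Hermitian. Examples are $Sp(2d,\mathbb R)$, $SU(p,q)$ and $SO_0(2,d)$ with $d\ge3$.

We measure the size of $g\in G$ by $\beta(g)=\log\|\Pi(g)\|$, where $\Pi$ is a standard irreducible representation recalled in 4.1. For $G=Sp(2d,\mathbb R)$,
$$\beta(g)=(d+1)\log\big(\sigma_1(g)\cdots\sigma_d(g)\big),$$
where $\sigma_1\ge\sigma_2\ge\dots$ are the singular values. Put $\beta_\infty(g)=\lim\beta(g^n)/n$.

**Theorem 1.2.A.** *Let $H\in G$ and $m\ge1$. For almost every $(R_1,\dots,R_m)\in G^m$ there is a constant $C$ with the following property. If $w$ is a product of $n$ factors, of which $k\ge1$ are taken from $R_1,\dots,R_m$ and the others equal $H$, then*
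$$\beta(w)\ \ge\ n\,\beta_\infty(H)-Ck\log\frac{2n}{k}.$$

When $G$ is a matrix group, the Cartan decomposition shows that $\beta(g)$ and $\log\|g\|$ agree up to multiplicative and additive constants. Since $\varepsilon\log(2/\varepsilon)\to0$ as $\varepsilon\to0$, we obtain the following.

**Corollary 1.2.B.** *Let $G$ be a matrix group of Hermitian type, and let $H\in G$ have spectral radius greater than $1$. Then $(H,R)$ resists impurities for almost every $R\in G$.*

So the assertion of the Bochi–Fayad conjecture holds in every group of Hermitian type, whatever its rank.

### 1.3 The lower spectral radius

The *lower spectral radius* of a pair of matrices is
$$\check\varrho(H,R)=\inf_w\|w\|^{1/|w|},$$
where $w$ runs over all non-empty products and $|w|$ is the number of factors. It is upper semi-continuous, hence continuous on a residual set.

Bochi and Morris [BM] constructed discontinuities, including higher-dimensional ones. All their examples preserve a finite union of subspaces. They expected that this rigidity is unnecessary and that the set of discontinuities may be large. We confirm this in every dimension.

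**Theorem 1.3.A.** *Let $\Gamma=GL(d,\mathbb R)$ with $d\ge2$, or $\Gamma=SL(d,\mathbb R)$ with $d\ge3$. There is a non-empty open set $\mathcal U\subset\Gamma^2$ such that $\check\varrho:\Gamma^2\to\mathbb R$ is discontinuous at almost every point of $\mathcal U$.*

The restriction $d\ge3$ in the second case is necessary, because $\check\varrho$ is continuous on $SL(2,\mathbb R)^2$ [BM].

### 1.4 Entropy and domination

The constant sequence $H,H,\dots$ can be replaced by any process of zero entropy. Given $A_1,\dots,A_m\in G$ and a shift-invariant probability measure $\mu$ on $\{1,\dots,m\}^{\mathbb N}$, write $h(\mu)$ for the entropy and put
$$\chi(\mu)=\lim_{n\to\infty}\frac1n\int\beta(A_{x_1}\cdots A_{x_n})\,d\mu(x).$$
For $Sp(2d,\mathbb R)$ this is $d+1$ times the sum of the positive Lyapunov exponents.

**Theorem 1.4.A.** *There is $\kappa=\kappa(G)$ such that for almost every $(A_1,\dots,A_m)\in G^m$ and every invariant $\mu$,*
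$$\liminf_{\mu'\to\mu}\chi(\mu')\ \ge\ \chi(\mu)-\kappa\,h(\mu).$$
*Here $\mu'$ runs over invariant measures, with the weak topology. In particular $\chi$ is continuous at every measure of zero entropy.*

A tuple of matrices is *dominated* if, for some $i$, the ratio $\sigma_{i+1}(w)/\sigma_i(w)$ decays exponentially in $|w|$, uniformly over all products $w$. In $SL(2,\mathbb R)$ domination is equivalent to $\check\varrho>1$. In higher rank the equivalence fails on a set of positive measure.

**Theorem 1.4.B.** *There is an open set $\mathcal O\subset Sp(4,\mathbb R)^2$ which contains no dominated pair, and in which the pairs with $\check\varrho>1$ have positive measure.*

### 1.5 A bound on cancellation

All these results come from one inequality. Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$.

Let $V=V_0\oplus\dots\oplus V_N$, $N\ge1$, be a finite-dimensional normed complex vector space with $V_0=\mathbb Cv$, $v\neq0$. Let $\ell(x)v$ be the component of $x$ in $V_0$. Let $T(z)$ act on $V_j$ by $z^j$, so that $T(0)x=\ell(x)v$.

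**Definition 1.5.A.** A set $\mathcal C\subset V\setminus\{0\}$ is an *admissible cone* if:

- $\mathcal C$ contains $v$, spans $V$, and is invariant under non-zero scalars;
- $\|x\|\le \mathrm{const}\cdot|\ell(x)|$ for all $x\in\mathcal C$;
- $T(z)\mathcal C\subset\mathcal C$ whenever $|z|\le1$.

Let $\{\phi_s\}$ be a countable family of linear operators with $\phi_s\mathcal C\subset\mathcal C$. For a non-empty word $w=s_1\dots s_k$ put
$$w(z)=\phi_{s_1}T(z)\cdots\phi_{s_k}T(z).$$

**Theorem 1.5.B.** *There is a constant $\kappa$, depending only on $V$ and $\mathcal C$, with the following property. Let $\mathcal B$ be a set of non-empty words of length at most $B$. Let $p:\mathcal B\to(0,1]$ satisfy $\sum p(u)\le1$, and let $0<\delta\le1/2$. Then for all $t\in\mathbb T$ outside a set of measure at most $\delta$, the inequality*
$$\big\|(u_1\cdots u_k)(e(t))\big\|\ \ge\ \prod_{i=1}^k\Big(\frac{\delta\,p(u_i)}{B}\Big)^{\kappa}\,\big\|u_i(e(t))\big\|$$
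*holds simultaneously for all $k\ge1$ and all $u_1,\dots,u_k\in\mathcal B$.*

### 1.6 Discussion and open problems

**1.6.A. Earlier work.** Fayad and Krikorian [FK] treated $n^\alpha$ impurities in $SL(2,\mathbb R)$ for $\alpha<1/2$, and [AR] improved this as stated above. Morris [M] studied analogous questions for certain low-rank pairs. For comparison with 1.4.B, see the robustly quasi-isometrically embedded free semigroups in $GL(3,\mathbb C)$ constructed by Tsouvalas [T].

**1.6.B. Credits for the tools.** Continuing the rotation parameter into the unit disc is Herman's method [Her]. It was developed by Avila and Bochi [AB], and for pseudo-unitary and symplectic cocycles by Sadel [Sad] and Xu [X].

Polterovich and Rudnick [PR] estimate products with arbitrary inserted factors in two ways: by sub-additive functions, and by a polynomial in the parameter whose extreme coefficient is multiplicative. Both devices appear below.

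Formula (3.2.A) is a finite version of the Thouless formula (cf. [CS]). Lemma 3.2.B is a form of the classical boundedness of the Maslov cocycle (cf. [BG]). The weights in 4.3 are the usual mixture weights of universal coding.

The new ingredient is Theorem 2.1.A. A union bound over words controls each scale separately and loses a factor equal to the number of scales. We bound the sum over all scales at once. No hyperbolic geometry is used, which is why the rank plays no role.

**1.6.C. What is not proved.** We do not prove 1.2.B for $SL(2,\mathbb C)$, or for almost every pair in $SL(d,\mathbb R)$ with $d\ge3$. In the latter group our cone is preserved only by a proper subsemigroup. For $Sp(2d,\mathbb R)$, Theorem 1.4.A concerns the sum of the positive exponents, and we leave open the continuity of the individual ones.

**Contents**

Section 2. Sub-additive families of measures.

Section 3. Products which preserve a cone.

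Section 4. Growth in groups of Hermitian type.

Section 5. Discontinuity of the lower spectral radius.

## 2. Sub-additive families of measures

### 2.1 Logarithmic potentials

Let $S$ be a countable alphabet and let $B\ge1$. All words are non-empty. Suppose that every word $w$ is assigned a positive Borel measure $\nu_w$ on $\mathbb T$, and that
$$\nu_w(\mathbb T)\le B|w|,\qquad \nu_{uu'}(I)\le\nu_u(I)+\nu_{u'}(I)+1$$
for all words $w,u,u'$ and all arcs $I$. Put
$$U_w(t)=\int_{\mathbb T}\log\frac1{|\sin\pi(t-y)|}\,d\nu_w(y).$$

**Theorem 2.1.A.** *Let $p:S\to(0,1]$ satisfy $\sum p(s)\le1$, and let $0<\delta\le1/2$. For all $t$ outside a set of measure at most $\delta$, every word $w=s_1\dots s_k$ satisfies*
$$U_w(t)\le\sum_{i=1}^kU_{s_i}(t)+10^4\sum_{i=1}^k\log\frac{B}{\delta\,p(s_i)}.$$

### 2.2 Proof of 2.1.A

The statement does not depend on the base of the logarithm. In this proof we use base $2$.

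The set $A_r(t)=\{y:|\sin\pi(t-y)|<2^{-r}\}$ is an arc centred at $t$, of length at most $2^{-r}$, and
$$U_w(t)=\int_0^\infty\nu_w(A_r(t))\,dr.$$
Put
$$r_0=\lceil2\log(B/\delta)\rceil+12,\qquad r_j=4^jr_0,\qquad L(w)=\sum_{i=1}^k\Big(r_0+\log\frac1{p(s_i)}\Big).$$

**1) Very small scales.** By Fubini's theorem,
$$\sum_w\int_{\mathbb T}\int_{L(w)}^\infty\nu_w(A_r(t))\,dr\,dt
\le\frac{B}{\ln2}\sum_w|w|\,2^{-L(w)}
\le\frac B{\ln 2}\sum_{k\ge1}k2^{-kr_0}\le\frac\delta2 .$$
Hence, outside a set of measure at most $\delta/2$,
$$\int_{L(w)}^\infty\nu_w(A_r(t))\,dr\le1\quad\text{for all }w.\tag{2.2.A}$$

**2) Weights which reward resonance.** Divide $\mathbb T$ into $2^{r_j}$ equal half-open dyadic arcs, called *$j$-cells*. Let $I_j(t)$ be the union of the $j$-cell containing $t$ and its two neighbours.

Call a word $u$ *$j$-resonant* at $t$ if $\nu_u(I_j(t))\ge1$, and let $1_j(u)$ be the indicator of this event. It is constant on $j$-cells. It equals $1$ on at most $3B|u|$ of them, so
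$$\int_{\mathbb T}\frac{1_j(u)}{B|u|}\,dt\le3\cdot2^{-r_j}.\tag{2.2.B}$$

Define weights $f_j,g_j$ on words, depending on $t$. Start with $f_1(s_1\dots s_k)=\prod_i(p(s_i)/2)$, and for $j\ge1$ set
$$g_j(u)=\frac{f_j(u)}4\Big(1+2^{r_j/4}\frac{1_j(u)}{B|u|}\Big),\qquad
f_{j+1}(w)=\sum_{w=u_1\cdots u_l}g_j(u_1)\cdots g_j(u_l).$$
The last sum is over all factorizations of $w$ into any number of words. Note that $f_j(u)$ is constant on $(j-1)$-cells. Put
$$Z_j=2^{r_j/4}\sum_uf_j(u)\frac{1_j(u)}{B|u|},\qquad \Omega_j=\{t: Z_1,\dots,Z_j\le1\},\qquad\Omega_0=\mathbb T.$$

We have $\sum_u f_1(u)\le1$. If $\sum_u f_j(u)\le1$ and $Z_j\le1$, then $\sum_u g_j(u)\le1/2$, and so $\sum_u f_{j+1}(u)\le\sum_{l\ge1}2^{-l}=1$. By induction,
$$\sum_uf_j(u)\le1\quad\text{on }\Omega_{j-1}.\tag{2.2.C}$$

The set $\Omega_{j-1}$ is a union of at most $2^{r_{j-1}}$ cells of level $j-1$. Applying (2.2.B) and (2.2.C) on each of them gives
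$$\int_{\Omega_{j-1}}Z_j\,dt\le2^{r_j/4}\cdot2^{r_{j-1}}\cdot3\cdot2^{-r_j}=3\cdot2^{-r_j/2}.$$
Thus the complement of $\bigcap_j\Omega_j$ has measure at most $3\sum_{j\ge1}2^{-r_j/2}\le\delta/2$.

From now on fix $t\in\bigcap_j\Omega_j$ satisfying (2.2.A).

**3) Cutting a word.** Fix $w=s_1\dots s_k$ and write $L=L(w)$. Let $J\ge1$ be the least integer with $r_{J+1}\ge L$. Then $r_J\le4L$.

We construct successively finer partitions $\mathcal P_{J+1},\mathcal P_J,\dots,\mathcal P_1$ of $w$ into subwords. Start with $\mathcal P_{J+1}=\{w\}$. To obtain $\mathcal P_j$, take each piece of $\mathcal P_{j+1}$ and cut off its shortest $j$-resonant prefix. Repeat on what is left, for as long as such a prefix exists. The final remainder is either empty or not $j$-resonant.

Let $n_j$ be the total number of resonant prefixes cut off, and let $q_j$ be the number of pieces of $\mathcal P_j$. Then $q_j\le q_{j+1}+n_j$, so $q_j\le1+n_j+\dots+n_J$. With
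$$\Sigma=\sum_{j=1}^Jr_jn_j,\qquad\Theta=\sum_{j=1}^Jr_jq_j,$$
summation of a geometric series gives
$$\Theta\le\tfrac43(r_J+\Sigma)\le\tfrac43(4L+\Sigma).\tag{2.2.D}$$

Let $I\subset I_j(t)$ be an arc. A non-resonant piece $u\in\mathcal P_j$ has $\nu_u(I)<1$. A resonant piece $u$ with last letter $s$ has no resonant proper prefix, so $\nu_u(I)\le\nu_s(I)+2$. Joining the pieces by sub-additivity, we get
$$\nu_w(I)\le\sum_{i=1}^k\nu_{s_i}(I)+3q_j.\tag{2.2.E}$$

**4) Adding up the rewards.** By the definition of $f_{j+1}$,
$$\prod_{u\in\mathcal P_{j+1}}f_{j+1}(u)\ \ge\ \prod_{u\in\mathcal P_j}g_j(u)\ \ge\ 4^{-q_j}\prod_{u\in\mathcal P_j}f_j(u)\prod_{\substack{u\in\mathcal P_j\\ j\text{-resonant}}}\frac{2^{r_j/4}}{B|u|}.$$
Since $\log x\le x$, we have $\log(B|u|)\le r_j/8+B|u|2^{-r_j/8}$. The pieces have total length $k$. So the logarithm of the last product is at least
$$\tfrac18 r_jn_j-Bk\,2^{-r_j/8}.$$

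Multiply the inequalities for $j=1,\dots,J$ and take logarithms. We use three facts:

- $f_{J+1}(w)\le1$, by (2.2.C);
- $\prod_{u\in\mathcal P_1}f_1(u)=f_1(w)\ge2^{-L}$;
- $Bk\sum_{j\ge1}2^{-r_j/8}\le 2Bk\,2^{-r_0/2}\le k\le L$.

The result is
$$\frac\Sigma8\le2L+2\sum_{j=1}^Jq_j\le2L+\frac{\Theta}{24},$$
where the last step uses $r_j\ge48$. Thus $\Sigma\le16L+\Theta/3$. Together with (2.2.D) this gives
$$\Theta\le48L.$$

**5) Conclusion.** We bound $\nu_w(A_r(t))$ in three ranges of $r$.

For $r\le r_1$, sub-additivity bounds it by $\sum_i\nu_{s_i}(A_r(t))+k$. For $r_j\le r\le r_{j+1}$ with $1\le j\le J$, we have $A_r(t)\subset I_j(t)$, and (2.2.E) applies. For $r\ge r_{J+1}$ we use (2.2.A). Integrating in $r$,
$$U_w(t)\le\sum_iU_{s_i}(t)+kr_1+9\Theta+1\le\sum_iU_{s_i}(t)+437L.$$
Finally $r_0\le15\log(B/\delta)$, so $L\le15\sum_i\log\big(B/(\delta p(s_i))\big)$. ∎

## 3. Products which preserve a cone

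We work in the setting of 1.5.

### 3.1 One coefficient controls the norm

**Lemma 3.1.A.** *There is $c>0$ such that $c\|\phi\|\le|\ell(\phi v)|\le c^{-1}\|\phi\|$ for every operator $\phi$ with $\phi\,\mathcal C\subset\mathcal C$.*

**Proof.** Let $x\in\mathcal C$. The polynomial $Q(\xi)=\ell(\phi T(\xi)x)$ has degree at most $N$ and no zeros in the closed unit disc. Factoring it gives $|Q(1)|\le2^N|Q(0)|$. Therefore
$$\|\phi x\|\le \mathrm{const}\cdot|\ell(\phi x)|\le\mathrm{const}\cdot2^N|\ell(x)|\,|\ell(\phi v)|.$$
Applying this to a basis of $V$ contained in $\mathcal C$ proves the first inequality. The second is obvious. ∎

### 3.2 A quasi-morphism with values in measures

For a word $w=s_1\dots s_k$ put $P_w(z)=\ell(w(z)v)$. This polynomial has degree at most $Nk$. It has no zeros in the closed unit disc, because there $w(z)v\in\mathcal C$. Hence
$$P_w(z)=P_w(0)\prod_{j=1}^{Nk}(1-\alpha_jz),\qquad|\alpha_j|<1,\qquad P_w(0)=\prod_{i=1}^k\ell(\phi_{s_i}v),$$
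where some $\alpha_j$ may vanish. Define a positive measure of mass $k$ on $\mathbb T$ by
$$d\nu_w(y)=\frac1N\sum_{j=1}^{Nk}\mathrm{Re}\,\frac{1+\alpha_je(y)}{1-\alpha_je(y)}\,dy.$$

Comparison of Fourier series shows that, for $|\alpha|<1$,
$$\int_{\mathbb T}\log|e(t)-e(y)|\ \mathrm{Re}\,\frac{1+\alpha e(y)}{1-\alpha e(y)}\,dy=\log|1-\alpha e(t)|.$$
Since $|e(t)-e(y)|=2|\sin\pi(t-y)|$, it follows that
$$\log|P_w(e(t))|=\log|P_w(0)|+N|w|\log2-N\,U_w(t).\tag{3.2.A}$$

**Lemma 3.2.B.** *For all words $u,u'$ and all arcs $I$,*
$$|\nu_{uu'}(I)-\nu_u(I)-\nu_{u'}(I)|\le1 .$$

**Proof.** We have
$$\mathrm{Re}\,\frac{1+\alpha e(y)}{1-\alpha e(y)}=1-\frac1\pi\frac d{dy}\arg(1-\alpha e(y)).$$
Writing $\Delta_I$ for the increment along $I$, we obtain
$$\nu_w(I)=|w|\,|I|-\frac1{N\pi}\Delta_I\arg P_w(e(\cdot)).$$

Consider the polynomial
$$Q(z,\xi)=\ell\big(u(z)\,T(\xi)\,u'(z)v\big).$$
It has no zeros in the closed unit bidisc, so it has a continuous argument there. Moreover $Q(z,1)=P_{uu'}(z)$ and $Q(z,0)=P_u(z)P_{u'}(z)$.

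For fixed $z$, the quotient $Q(z,\xi)/Q(z,0)$ is a product of at most $N$ factors $1-\alpha\xi$ with $|\alpha|<1$. Each factor has positive real part for $|\xi|\le1$. Hence
$$|\arg Q(z,1)-\arg Q(z,0)|\le N\pi/2.$$
The increment of this difference along $I$ is thus at most $N\pi$ in absolute value. ∎

**Proof of Theorem 1.5.B.** Regard $\mathcal B$ as an alphabet. To a word in this alphabet assign the measure of the corresponding concatenation. By 3.2.B, Theorem 2.1.A applies.

The first two terms on the right of (3.2.A) are additive under concatenation. So, outside a set of measure at most $\delta$,
$$|P_{u_1\cdots u_k}(e(t))|\ge\prod_{i=1}^k\Big(\frac{\delta p(u_i)}B\Big)^{10^4N}|P_{u_i}(e(t))|.$$
Lemma 3.1.A converts this into an inequality between norms, at the cost of a factor $c^{k+1}$. Since $\delta p(u_i)/B\le1/2$, that factor is absorbed by increasing the exponent. ∎

### 3.3 Impurities

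Write $\varrho(H)$ for the spectral radius of $H$.

**Proposition 3.3.A.** *Let $H,R_1,\dots,R_m$ be invertible operators which map $\mathcal C$ into itself. For almost every $t$ there is $C$ with the following property. If $w$ is a product of $n$ factors, of which $k\ge1$ have the form $R_iT(e(t))$ and the others equal $H$, then*
$$\log\|w\|\ge n\log\varrho(H)-Ck\log(2n/k).$$

**Proof.** Put $R_0=\mathrm{Id}$. Use the letters $(a,i)$, where $a\ge0$ and $0\le i\le m$, with
$$\phi_{(a,i)}=H^aR_i,\qquad p(a,i)=\frac1{(m+1)(a+1)(a+2)}.$$
Take $B=1$. Almost every $t$ satisfies the conclusion of 1.5.B for some $\delta$.

The product $wT(e(t))$ is given by a word of $k+1$ letters $(a_j,i_j)$ with $\sum a_j=n-k$. Also $\|H^aR_i\|\ge\varrho(H)^a/\|R_i^{-1}\|$. Hence
$$\log\|w\|\ge(n-k)\log\varrho(H)-C'\sum_{j=1}^{k+1}\log(a_j+2),$$
with $C'$ independent of $w$. By concavity, the last sum is at most
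$$(k+1)\log\Big(2+\frac n{k+1}\Big)\le4k\log\frac{2n}k.$$
The term $k\log\varrho(H)$ is absorbed in the same error. ∎

### 3.4 From almost every parameter to almost every tuple

Let $(h^t)$ be a one-parameter subgroup of a Lie group $\Gamma$, equipped with right Haar measure. For every Borel set $X\subset\Gamma^m$,
$$\mathrm{measure}(X)=\int_{\Gamma^m}\big|\{t\in[0,1]:(R_1h^t,\dots,R_mh^t)\in X\}\big|\,dR_1\cdots dR_m.\tag{3.4.A}$$
This follows from Fubini's theorem and right invariance. The sets to which we apply it are described by countably many inequalities between continuous functions, so they are Borel.

## 4. Growth in groups of Hermitian type

### 4.1 The cone over the bounded domain

Let $K\subset G$ be a maximal compact subgroup. The centre of its Lie algebra contains an element $Z$ for which
$$\mathfrak g_{\mathbb C}=\mathfrak p^-\oplus\mathfrak k_{\mathbb C}\oplus\mathfrak p^+$$
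is the eigenspace decomposition of $\mathrm{ad}\,Z$, with eigenvalues $-i,0,i$. Put $h^t=\exp(2\pi tZ)$.

Let $P$ be the normalizer of $\mathfrak p^-$ in the complex adjoint group. We use the Harish-Chandra realization in the following form (see [Hel, Ch. VIII, §7] and [Sat, Ch. II, §4]). There is a bounded convex domain $\mathcal D\subset\mathfrak p^+$, containing $0$ and invariant under scalars of modulus $1$, such that
$$\mathrm{Ad}(G)\,P=\exp(\mathcal D)\,P.$$

Let $D=\dim\mathfrak p^-$. Give $\mathfrak p^-,\mathfrak k_{\mathbb C},\mathfrak p^+$ the degrees $0,1,2$. This grades $\Lambda^D\mathfrak g_{\mathbb C}$. Its part of degree zero is the line $\Lambda^D\mathfrak p^-=\mathbb Cv$, which is preserved by $P$. Put
$$\mathcal C=\mathbb C^*\cdot Gv=\mathbb C^*\cdot\exp(\mathcal D)v.$$

Every $X\in\mathfrak p^+$ raises degrees by one. Therefore
$$\ell(\exp(X)v)=1,\qquad T(z)\exp(X)v=\exp(zX)v.$$
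Since $\mathcal D$ is bounded and $z\mathcal D\subset\mathcal D$ for $|z|\le1$, the span $V$ of $\mathcal C$ is a graded subspace and $\mathcal C$ is an admissible cone in it.

Let $\Pi$ be the representation of $G$ on $V$. Choose a Hermitian norm invariant under the compact real form containing $\mathrm{Ad}(K)$. Every $\Pi(g)$ preserves $\mathcal C$, and
$$\Pi(h^t)=e(-Dt)\,T(e(t)).\tag{4.1.A}$$

The representation $\Pi$ is irreducible, with lowest weight vector $v$. For $Sp(2d,\mathbb R)$ we have $\mathfrak p^+\cong\mathrm{Sym}^2\mathbb C^d$. The highest weight is then $(d+1)(\epsilon_1+\dots+\epsilon_d)$, which gives the formula for $\beta$ in 1.2.

### 4.2 Proof of 1.2.A

Apply 3.3.A to $\Pi(H),\Pi(R_1),\dots,\Pi(R_m)$, and note that $\log\varrho(\Pi(H))=\beta_\infty(H)$. By (4.1.A), for every tuple $(R_i)$ and almost every $t$, the tuple $(R_ih^t)$ satisfies the required inequality. By (3.4.A) the exceptional tuples form a null set. ∎

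### 4.3 Proof of 1.4.A

**1) The weights.** Enumerate all pairs $(l_i,q_i)$, $i\ge1$, where $l_i\ge1$ and $q_i$ is a positive rational probability vector on the words of length $l_i$. Let $\mathbb P_i$ be the law of an infinite concatenation of independent words with distribution $q_i$. For a word $u$ with cylinder $[u]$, put
$$p(u)=\sum_i2^{-i}\,\mathbb P_i[u].$$
For each $B$, these weights sum to $1$ over the words of length $B$.

For every invariant $\mu$ and every $i$,
$$\sum_{|u|=B}\mu[u]\log\frac1{p(u)}\le i\log2+\Big\lceil\frac B{l_i}\Big\rceil\sum_{|x|=l_i}\mu[x]\log\frac1{q_i(x)}.$$
Take $l_i$ large and $q_i$ close to the corresponding marginal of $\mu$. This gives
$$\limsup_{B\to\infty}\frac1B\sum_{|u|=B}\mu[u]\log\frac1{p(u)}\le h(\mu).\tag{4.3.A}$$

**2) The good tuples.** Write $A_u$ for the product corresponding to $u$. Apply 1.5.B to the words of length $B$, with $\delta=1/(2B^2)$. By the Borel–Cantelli lemma and (3.4.A), almost every tuple has the following property. For all large $B$ and all words $u_1,\dots,u_k$ of length $B$,
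$$\beta(A_{u_1}\cdots A_{u_k})\ge\sum_{i=1}^k\Big(\beta(A_{u_i})-\kappa\log\frac{2B^3}{p(u_i)}\Big).$$

**3) Passing to the limit.** Integrate against an invariant measure $\mu'$, divide by $kB$, and let $k\to\infty$:
$$\chi(\mu')\ge\frac1B\sum_{|u|=B}\mu'[u]\Big(\beta(A_u)-\kappa\log\frac{2B^3}{p(u)}\Big).$$
The right side is continuous in $\mu'$. Let $\mu'\to\mu$, then let $B\to\infty$ and use (4.3.A). This proves the stated inequality.

By sub-additivity, $\chi$ is an infimum of continuous functions, so it is upper semi-continuous. Continuity at measures of zero entropy follows. ∎

### 4.4 Proof of 1.4.B

Let $\mathcal O$ consist of the pairs $(A_1,A_2)$ such that:

- $A_1$ has simple real eigenvalues $a^{\pm1}$ with $|a|>1$, and two non-real eigenvalues, necessarily of modulus $1$;
- $A_2$ has a non-real eigenvalue of modulus greater than $1$.

This set is open. Order eigenvalues by decreasing modulus. The second and third eigenvalues of $A_1$ have equal modulus. So do the first two, and the last two, eigenvalues of $A_2$. Taking powers, we see that no pair in $\mathcal O$ is dominated.

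Identify $\mathbb R^4$ with $\mathbb R^2\otimes\mathbb R^2$, where the symplectic form is the tensor product of the area form and the Euclidean product. We may take $h^t=\mathrm{Rot}(\pi t)\otimes\mathrm{Id}$. Put $M=\mathrm{diag}(\lambda,\lambda^{-1})$ and
$$A_1=M\otimes\mathrm{diag}(1,0)+\mathrm{Id}\otimes\mathrm{diag}(0,1),\qquad A_2=M\otimes\mathrm{Rot}(1).$$
Then $(A_1h^t,A_2h^t)\in\mathcal O$ whenever $0<t<1$ and $(\lambda+\lambda^{-1})|\cos\pi t|>2$.

Choose $\lambda$ so large that these $t$ contain a compact set of measure $1/2$, and that $\beta(A_i)>1+\kappa\log8$ for $i=1,2$. For every sufficiently close pair $(A_1',A_2')$, the same bound on $\beta$ holds, and $(A_1'h^t,A_2'h^t)\in\mathcal O$ for all $t$ in that compact set.

Apply 1.5.B to such a pair with $B=1$, $p\equiv1/2$ and $\delta=1/4$. For a set of $t$ of measure at least $1/4$, the pair $(A_1'h^t,A_2'h^t)$ lies in $\mathcal O$ and all its products satisfy $\beta(w)\ge|w|$. For these $t$ we have $\check\varrho>1$. Now use (3.4.A). ∎

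## 5. Discontinuity of the lower spectral radius

### 5.1 A cone of oriented planes

Write $\mathbb R^d=E\oplus F$, where $E$ is spanned by $e_1,e_2$ and $F$ by the remaining basis vectors. Let $\mathcal G$ be the compact set of planes which are graphs of linear maps $Y:E\to F$ with $|Ye_1|^2+|Ye_2|^2\le1$. Orient these planes by projection to $E$. Put
$$\mathcal C=\{x+iy:\ (x,y)\text{ is a positive basis of a plane in }\mathcal G\}\subset\mathbb C^d.$$
Let $v=e_1+ie_2$. Grade $\mathbb C^d$ by $V_0=\mathbb Cv$, $V_1=F_{\mathbb C}$ and $V_2=\mathbb C\bar v$.

**Lemma 5.1.A.** *The cone $\mathcal C$ is admissible.*

**Proof.** The real and imaginary parts of $av+b\bar v$ span oriented area $|a|^2-|b|^2$. Writing $\eta=Yv$, we see that $\mathcal C$ consists of the non-zero multiples of the vectors
$$v+(\eta+\tau\bar\eta)+\tau\bar v,\qquad|\tau|<1,\quad\eta\in F_{\mathbb C},\quad|\eta|\le1.$$
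The first two conditions of 1.5.A follow.

For $|z|=1$, the operator $T(z)$ replaces $(\tau,\eta)$ by $(z^2\tau,z\eta)$, so it preserves $\mathcal C$. Since the operators $T(z)$ commute, it remains to treat the case $z,\tau\in[0,1)$. Then $\tau$ is replaced by $z^2\tau$, while the real and imaginary parts of $\eta$ are multiplied by
$$\frac{z(1+\tau)}{1+z^2\tau}\qquad\text{and}\qquad\frac{z(1-\tau)}{1-z^2\tau}.$$
Both numbers lie in $[0,1]$, because $1\pm z^2\tau-z(1\pm\tau)=(1-z)(1\mp z\tau)\ge0$. ∎

Let $\mathcal S\subset\Gamma$ be the semigroup of matrices which map $\mathcal G$ into itself, preserving orientations. Its elements preserve $\mathcal C$. It contains the one-parameter group
$$h^t=\mathrm{Rot}(2\pi t)\oplus\mathrm{Id}_F=e(-t)\,T(e(t)).$$
By 3.3.A and (3.4.A), for almost every $(H,R)\in\mathcal S^2$ there is $C$ such that
$$\log\|w\|\ge n\log\varrho(H)-Ck\log(2n/k)\tag{5.1.B}$$
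for every product $w$ of length $n$ with $k\ge1$ impurities.

### 5.2 Proof of 1.3.A

Put
$$H_0=\mathrm{diag}(8,2)\oplus a_1\mathrm{Id}_F,\qquad R_0=8\,\mathrm{Rot}(1)\oplus a_2\mathrm{Id}_F.$$
When $d\ge3$, choose $a_1,a_2\in(0,1)$ so that both determinants equal $1$.

Both matrices reduce the norm of $Y$ by a factor of at least $2$, so they lie in the interior of $\mathcal S$. Let $\mathcal U\subset\mathcal S^2$ be a small open neighbourhood of $(H_0,R_0)$. For $(H,R)\in\mathcal U$, the two leading eigenvalues $\lambda_1>\lambda_2>0$ of $H$ are real and simple. The two leading eigenvalues $\zeta,\bar\zeta$ of $R$ are non-real and simple. In each case the other eigenvalues have strictly smaller modulus.

**1) For almost every $(H,R)\in\mathcal U$ we have $\check\varrho(H,R)>\sqrt{\lambda_1\lambda_2}$.**

There is a 2-form $\omega_H$, close to $dx_1\wedge dx_2$, with $H^*\omega_H=\lambda_1\lambda_2\,\omega_H$. Use it to measure area on the planes of $\mathcal G$. Then $H$ multiplies area by $\lambda_1\lambda_2$, which is close to $16$. The matrix $R$ multiplies area by factors uniformly close to $64$. For $\mathcal U$ small, these factors exceed $2\lambda_1\lambda_2$. Hence every product of length $n$ with $k$ impurities satisfies
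$$\|w\|^2\ge\|\Lambda^2w\|\ge c\,(\lambda_1\lambda_2)^n\,2^k.\tag{5.2.A}$$

Suppose that (5.1.B) holds. Choose $\varepsilon\in(0,1/2)$ with
$$C\varepsilon\log(2/\varepsilon)<\tfrac14\log(\lambda_1/\lambda_2).$$
If $k\le\varepsilon n$, then (5.1.B) gives $\|w\|\ge(\lambda_1^{3/4}\lambda_2^{1/4})^n$. This also holds for $k=0$. If $k>\varepsilon n$, then (5.2.A) gives $\|w\|\ge\sqrt c\,(2^\varepsilon\lambda_1\lambda_2)^{n/2}$. Both exponential rates exceed $\sqrt{\lambda_1\lambda_2}$, and the claim follows.

**2) For every $(H,R)\in\mathcal U$ there are $R'\in\Gamma$ arbitrarily close to $R$ with $\check\varrho(H,R')\le\sqrt{\lambda_1\lambda_2}$.**

This is the mechanism of Example 1.1.B, which is also used in [BM]. Write
$$H^a=\lambda_1^a\,x\otimes x^*+O(\lambda_2^a),$$
where $x$ and $x^*$ are leading right and left eigenvectors of $H$.

Let $R_s$ be obtained from $R$ by replacing the eigenvalues $\zeta,\bar\zeta$ with $\zeta e^{is},\bar\zeta e^{-is}$. Their eigenvectors, and the restriction of $R$ to the complementary invariant subspace, are unchanged. Then $R_s$ is real and $\det R_s=\det R$. Uniformly in $s$,
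$$x^*(R_s^jx)=\mathrm{Re}\,(b\,\zeta^je^{ijs})+o(|\zeta|^j)\qquad(j\to\infty).$$
The coefficient $b$ depends continuously on $(H,R)$ and equals $1$ at $(H_0,R_0)$. So $b\ne0$ on $\mathcal U$.

For large $j$, the left side therefore changes sign on $|s|\le\pi/j$. Let $s$ be a zero there, and put $R'=R_s$. The leading term of $H^a(R')^jH^a$ vanishes, and
$$\|H^a(R')^jH^a\|=O\big((\lambda_1\lambda_2)^a\big)\qquad(a\to\infty).$$
This product has length $2a+j$, which proves the claim.

Claims 1) and 2) together show that $\check\varrho$ is discontinuous at almost every point of $\mathcal U$. ∎
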